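\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\JB}[1]{\langle #1\rangle}
\newcommand{\G}{\mathcal G}
\newcommand{\D}{\mathcal D}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\R}{\mathcal R}
\newcommand{\mm}{\mathfrak m}
\newcommand{\one}{\mathbf 1}
\newcommand{\les}{\lesssim}
\newcommand{\eps}{\epsilon}
\newcommand{\wh}{\widehat}

\title[The Gevrey-3 threshold for the Stokes-transport equation]{The sharp Gevrey threshold for the three-dimensional Couette flow in the Stokes-transport equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

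\begin{abstract}
We determine the Gevrey regularity needed for asymptotic stability of the stably stratified Couette flow in the Stokes-transport equation on $\mathbb T\times\mathbb R\times\mathbb T$. Sinambela, Zhao and Zi proved stability in the Gevrey-$\frac1s$ class for $s>\frac12$. We show that it holds if and only if $s\ge\frac13$. For $s\ge\frac13$ the Gevrey radius is arbitrary and no mean or localization condition is needed. For $s<\frac13$ there are arbitrarily small perturbations whose profile is unbounded in $H^2$ and whose velocity is not $O(t^{-3})$, and this behavior is generic in the sense of Baire. At $s=\frac13$, in a norm with small radius $\lambda$ and a fixed Sobolev correction, the stability threshold is comparable to $\lambda^3$.
\end{abstract}
\maketitle

\section{Introduction}
A viscous fluid without inertia, driven by gravity through a transported density $\varrho$, obeys the Stokes-transport system
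\[
\partial_t\varrho+v\cdot\nabla\varrho=0,\qquad -\Delta v+\nabla\mathsf p=-\varrho e_2,\qquad \nabla\cdot v=0 .
\]
On $\mathbb T\times\mathbb R\times\mathbb T\ni(X,Y,Z)$, the Couette flow $v=(Y,0,0)$ with the density $\varrho=-Y$ is a steady state. A perturbation $(\Theta,U)$ of the density and the velocity solves
\begin{equation}\label{eq}
\begin{cases}
\partial_t\Theta+Y\partial_X\Theta+U\cdot\nabla\Theta=U^{(2)},\qquad \Theta(0)=\Theta_{\rm in},\\
-\Delta U+\nabla P=-\Theta e_2,\qquad \nabla\cdot U=0 .
\end{cases}
\end{equation}
Smooth solutions are global (Appendix \ref{app:wp}). The question is how fast $U$ decays, and whether the profile $\theta(t,x,y,z)=\Theta(t,x+ty,y,z)$ converges.

Sinambela, Zhao and Zi \cite{SZZ3} proved that $\theta$ converges and $U=O(t^{-3})$ for data of small size $\eps$ in the Gevrey space $\G^{\lambda;s}$ (see Section \ref{sec:not}), provided that $\frac12<s\le1$ and
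\begin{equation}\label{extra}
\int\Theta_{\rm in}=0,\qquad \int|Y\Theta_{\rm in}|<\eps,\qquad
\sup_\eta e^{\lambda|\eta|^s}|\wh\Theta_{\rm in}(0,\eta,0)|<\eps .
\end{equation}
Their restriction on $s$ comes from a lift-up effect, which couples the $X$-average of the solution to its other modes. They suggested that it could be relaxed, and conjectured that regularity below Gevrey-3 is insufficient. We know of no later improvement.

In two dimensions there is no lift-up. There, Gevrey-3 stability in a channel was proved in \cite{SZZ2} for a sufficiently large radius, with weights from the work of Masmoudi, Said-Houari and Zhao \cite{MSZ} on the Boussinesq system. A study of optimality is announced in \cite{SZZ2}, but to our knowledge it has not appeared. Endpoint stability theorems for the Euler and Vlasov--Poisson equations are in \cite{IJ} and \cite{IPWW}.

The obstruction in all of these problems is a chain of echoes. Nonlinear chains were constructed by Bedrossian \cite{B} for Vlasov--Poisson and by Deng and Masmoudi \cite{DM} for Euler; see Zhao and Zi \cite{ZZ} for a collisional model. Zillinger \cite{Z} found Gevrey-3 chains in a linearized Boussinesq system. Recently Luo \cite{L} built a Vlasov--Poisson solution with infinitely many chains, from data of size $\eps$ and Gevrey-3 radius comparable to $\eps^{1/3}$. The same balance between size and radius appears below.

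Our first theorem gives stability down to the endpoint. A subscript $0$ denotes the average in the first variable, a subscript $00$ the average in the first and third, and $f_{\ne}=f-f_0$.

\begin{theorem}\label{thm:stab}
Let $\frac13\le s\le1$ and $\lambda_{\rm in}>\lambda_\infty>0$. There are $\eps_0,C>0$ such that, if $\eps:=\|\Theta_{\rm in}\|_{\G^{\lambda_{\rm in};s}}\le\eps_0$, then for some $\theta_\infty$ with $\|\theta_\infty\|_{\G^{\lambda_\infty;s}}\le C\eps$ and all $t\ge0$,
\begin{align}
\|\theta(t)-\theta_\infty\|_{\G^{\lambda_\infty;s}}&\le C\big(\eps\JB t^{-3}+\eps^2\JB t^{-2}+\eps^3\JB t^{-1}\big),\label{scat}\\
\|\theta_0(t)-\theta_{00}(t)\|_{\G^{\lambda_\infty;s}}+\|U_0(t)\|_{L^2}&\le C\big(\eps\JB t^{-4}+\eps^2\JB t^{-3}\big),\label{dec0}\\
\|U_{\ne}(t)\|_{L^2}+\JB t\|U^{(2)}_{\ne}(t)\|_{L^2}&\le C\eps\JB t^{-3}.\label{dec1}
\end{align}
Moreover, there are absolute constants $\sigma_0,c_0>0$ with the following property. If $s=\frac13$, $0<\lambda\le1$ and $\eps:=\|\Theta_{\rm in}\|_{\G^{\lambda,\sigma_0;s}}\le c_0\lambda^3$, then the same conclusions hold with $\lambda_\infty=\lambda/2$ and an absolute constant $C$.
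\end{theorem}

Both the range of $s$ and the power $\lambda^3$ are sharp, even under \eqref{extra}.

\begin{theorem}\label{thm:inst}
For each $\sigma\ge0$ there are $\lambda_\sigma,C_\sigma>0$ such that the following holds. Suppose that either
\begin{enumerate}
\item[(i)] $0<s<\frac13$, $\lambda>0$ and $\eps>0$, or
\item[(ii)] $s=\frac13$, $0<\lambda\le\lambda_\sigma$ and $\eps\ge C_\sigma\lambda^3$.
\end{enumerate}
Then there are $c>0$, times $t^n\to\infty$ and $Z$-independent solutions $(\Theta^n,U^n)$ of \eqref{eq}, whose data satisfy $\|\Theta^n_{\rm in}\|_{\G^{\lambda,\sigma;s}}<\eps$ and \eqref{extra}, such that
\[
\|\theta^n(t)\|_{H^2}\ge c\,t^{5/4}\quad\text{and}\quad \|U^{n,(2)}(t)\|_{L^2}\ge c\,t^{-11/4}\qquad\text{at }t=t^n .
\]
\end{theorem}

\begin{cor}\label{cor}
Let $0<s<\frac13$ and $\lambda>0$. For all $\Theta_{\rm in}$ in a dense $G_\delta$ subset of $\G^{\lambda;s}$,
\[
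\limsup_{t\to\infty}\,t^{-1}\|\theta(t)\|_{H^2}=\limsup_{t\to\infty}\,t^{3}\|U^{(2)}(t)\|_{L^2}=\infty .
\]
\end{cor}

\begin{rem}
Thus the theorem of \cite{SZZ3} holds for $s\in(0,1]$ exactly when $s\ge\frac13$. In particular the conjecture made there is true. Theorem \ref{thm:stab} also removes \eqref{extra}, and \eqref{scat} refines the earlier rate $\eps\JB t^{-2}+\eps^2\JB t^{-1}$.
\end{rem}

\begin{rem}
The exponents $\frac54$ and $\frac{11}4$ are not claimed to be optimal, and we do not decide whether $\theta$ converges in $L^2$ when $s<\frac13$. Corollary \ref{cor} uses translations in $Y$, so its data need not satisfy \eqref{extra}.
\end{rem}

\subsection{Notations}\label{sec:not}
Solutions are real-valued. For $\xi=(k,\eta,\alpha)\in\mathbb Z\times\mathbb R\times\mathbb Z$ put
\[
|\xi|=|k|+|\eta|+|\alpha|,\qquad r=r(\xi)=\max\{1,|k|,|\eta|,|\alpha|\}.
\]
Integrals in $\xi$ include the sums over $k$ and $\alpha$. We normalize the Fourier transform by $f=\int\wh f(\xi)e^{i(kx+\eta y+\alpha z)}d\xi$, so that $\wh{fg}=\wh f*\wh g$. The Gevrey norms are
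\[
\|f\|_{\G^{\lambda,\sigma;s}}=\|r^\sigma e^{\lambda|\xi|^s}\wh f\|_{L^2},\qquad \G^{\lambda;s}=\G^{\lambda,0;s}.
\]
A Fourier multiplier and its symbol are denoted by the same letter, and $\JB t=(1+t^2)^{1/2}$. We write $f\les g$ for $f\le Cg$, and $f\approx g$ for $f\les g\les f$.

\subsection{Main ideas}
Let $p=k^2+(\eta-kt)^2+\alpha^2$. Solving the Stokes system turns \eqref{eq} into
\begin{equation}\label{eq:theta}
\partial_t\theta+d\theta+u\cdot\nabla\theta=0,\qquad \wh u=m\,\wh\theta ,
\end{equation}
where $u$ is $(U^{(1)}-tU^{(2)},U^{(2)},U^{(3)})$ written in the new variables, and
\[
d=\frac{k^2+\alpha^2}{p^2},\qquad
m=\frac{\big(k(\eta-kt)+t(k^2+\alpha^2),\ -(k^2+\alpha^2),\ \alpha(\eta-kt)\big)}{p^2}.
\]
Both symbols are zero when $k=\alpha=0$. We have $m\cdot\xi=0$, so $\nabla\cdot u=0$, and
\begin{equation}\label{m}
|m|\les\frac{\JB t(k^2+\alpha^2)}{p^2}+\frac{(k^2+\alpha^2)^{1/2}}{p^{3/2}}\les\frac{\JB t}p,\qquad |m^{(2)}|+|m^{(3)}|\les\frac1p .
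\end{equation}

Stability follows from a single weighted energy, in the framework of Bedrossian and Masmoudi \cite{BM}. The echo part of the weight is a variant of those in \cite{BM,MSZ}. As in \cite{LMZ,SZZ3}, it depends on the largest component of $\xi$. The top energy in \cite{SZZ3} grows like $t^{3/2}$, and its authors proposed making this growth depend on the frequency. We do this by giving the modes $k=0$ an extra weight slightly larger than $t^2d$. The lift-up then costs finitely many derivatives, and the energy itself makes $u_0$ integrable in time.

For the instability we follow \cite{DM} in placing a small wave packet on a low-frequency background at an intermediate time, and solving in both time directions. The backward bound comes from the same energy method. In the forward direction we choose the background so that the leading linear operator preserves positivity of the Fourier transform. One sequence of echoes then gives a lower bound, and a weighted $L^1_\xi$ functional gives a matching upper bound for the whole nonlinear perturbation. This replaces the high-order expansions of \cite{DM,L}.

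\section{Growth mechanisms and construction of the weights}

\subsection{Toy models}
This subsection is motivation only. If $\alpha=0$, then $m^{(1)}=\eta k^{-3}\JB{t-\eta/k}^{-4}$. In the presence of a low frequency of size $\eps$, the mode $k$ therefore excites the mode $k-1$ near $t=\eta/k$, with a gain $\eps\eta/k^3$. The product of the gains larger than one is $\exp(C(\eps\eta)^{1/3})$.

For $t\gg r$, the exchange between a zero mode and its neighbors is modeled by
\[
\partial_t\theta_{\ne}=\eps\,td\,\theta_0,\qquad \partial_t\theta_0+d\theta_0=\eps\,r^2t^{-3}\theta_{\ne},\qquad d=\frac{\alpha^2}{(\eta^2+\alpha^2)^2}\le r^{-2}.
\]
Once $\theta_0$ is multiplied by $t^2d$, both couplings are $O(\eps/t)$. Up to the time $1/d\les r^4$ this costs a power of $r$. Afterwards the damping allows the weight to grow a little faster.

\subsection{Construction of the weights}
Fix $0<\kappa\le\frac14$, $\lambda>0$, $0<s\le1$ and $\sigma\ge0$. In this section and in Section \ref{sec:energy}, implicit constants depend at most on $\sigma$. For $j\ge1$ let
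\[
\mu_j=\frac{\kappa r}{j^3},\qquad \beta_j=\JB{t-r/j},\qquad
\omega_j=\frac{\mu_j}{\beta_j(\beta_j+\mu_j)},\qquad
\omega(t,r)=\sum_{j\ge1}\Big(\omega_j+\frac1{j^2\beta_j^2}\Big).
\]
The weight with sign $+$ will be used forward in time. The weight with sign $-$ will be used backward, on a given interval $[0,t_0]$. Set
\begin{align*}
W^+&=\int_t^\infty\omega\,dt',&\Omega^+&=(\kappa r)^{1/3},&\ell^+&=(1+t)^{-1/12},&\Pi^+&=\Big(1+\frac{25r^4}{1+t}\Big)^{12},\\
W^-&=\int_0^t\omega\,dt',&\Omega^-&=\min\{\Omega^+,(\kappa t_0)^{1/2}\},&\ell^-&=1-\ell^+,&\Pi^-&=1 .
\end{align*}
The next lemma, whose constants are absolute, is proved in Appendix \ref{app:W}.

\begin{lemma}\label{lem:W}
Let $r,r',n\ge1$ and $|r-r'|\le n$. Then
\begin{enumerate}
\item[(a)] $W^\pm\les1+(\kappa r)^{1/3}$ and $W^-\les1+(\kappa t)^{1/2}$;
\item[(b)] $\omega(t,r)\les n^3\omega(t,r')$ and $r|\partial_rW^\pm|\les t\omega+r^{1/3}$;
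\item[(c)] $|W^\pm(t,r)-W^\pm(t,r')|\le C_0\big(\Omega^\pm(n)+\log 2n\big)$, where $t\le t_0$ for the sign $-$.
\end{enumerate}
\end{lemma}

With $\Gamma=\lambda(1+|\xi|)^s$, the main multipliers are $A^\pm=E^\pm M$, where
\begin{gather*}
E^\pm=r^\sigma\,\Pi^\pm\exp\big(\Gamma+\kappa\ell^\pm(\Gamma+r^{1/3})+8C_0\Omega^\pm+4W^\pm\big),\\
M=\begin{cases}\max\big\{1,\ \kappa|\eta|/(k^2\sqrt p)\big\},&k\ne0,\\[2pt]
\max\{1,t^2d\}\,\max\{1,td\}^{1/12},&k=0.\end{cases}
\end{gather*}
Note that $M=1$ if $t=0$ or $k=\alpha=0$. The dissipation will be measured by
\[
\nu=\omega+\kappa(\Gamma+r^{1/3})\JB t^{-13/12},\qquad \D=\nu+d\,\one_{k=0},\qquad
\tilde\nu=r^{1/3}\JB t^{-13/12}\le\nu/\kappa .
\]

\subsection{Basic properties of the multipliers}

\begin{lemma}[Non-zero modes]\label{lem:ne}
Let $k\ne0$.
\begin{enumerate}
\item[(a)] $|m|\les r^6\JB t^{-3}$ and $|m|/M+|m^{(2)}|+|m^{(3)}|\les\nu/\kappa$.
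\item[(b)] If $M>1$, then $|k|\le r^{1/3}$, $r/2\le|k|t\le2r$, and
\[
|\partial_t\log M|\le2\omega,\qquad M\les t\min\{\omega,\JB{\eta-kt}^{-1}\},\qquad r\JB t^{-3}M\les\tilde\nu .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $j=|k|$. The first bound in (a) follows from \eqref{m} and $\JB t\les r\sqrt p$. If $t\ge2r$, then $p\ge t^2/4$ and $|m|\les r^2t^{-3}\les\tilde\nu$. If $t\le2r$ and $\sqrt p\ge\JB t/4$, then $|m|\les\JB t^{-1}\les\tilde\nu$.

In the remaining case $\sqrt p<\JB t/4<r$, which forces $r=|\eta|$ and $k\eta>0$. Then $\beta:=\sqrt p/j\ge\beta_j$, and $\JB t\le\beta_j+r/j$ gives $\JB t\le2r/j$. Hence $|m|\les\kappa^{-1}\mu_j\beta^{-2}$, while $M=\max\{1,\mu_j/\beta\}$. Therefore
\[
|m|/M\les\kappa^{-1}\min\{\mu_j\beta_j^{-2},\beta_j^{-1}\}\le2\kappa^{-1}\omega_j .
\]
Also $1/p\le j^{-2}\beta_j^{-2}\le\omega$. This proves (a).

If $M>1$, then $\sqrt p<\kappa|\eta|/j^2$. So $r=|\eta|$, $|\eta-kt|\le r/4$, $j^3\le r$ and $\beta_j\le\sqrt p/j<\mu_j$. The last inequality gives $1/\beta_j\le2\omega_j$. The three bounds in (b) now follow from
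\[
|\partial_t\log M|\le \frac j{\sqrt p},\qquad M\le\frac{2t}{\sqrt p},\qquad \frac{rM}{t^3}\le\frac{r^2}{(jt)^3}\les\frac1r\les\frac1{\JB t}\les\tilde\nu .\qedhere
\]
\end{proof}

\begin{lemma}[Zero modes]\label{lem:0}
Let $k=0$ and $\alpha\ne0$, so that $\frac14r^{-4}\le d\le r^{-2}$.
\begin{enumerate}
\item[(a)] $|m^{(1)}|\le t$, $|m^{(2)}|+|m^{(3)}|\les1$, $M^{-1}\les r^5\JB t^{-25/12}$ and $|m|/M\les\tilde\nu$.
\item[(b)] If $M>1$, then $t\ge\max\{r,2|\eta|\}$, and
\[
M\le t^{25/12}d,\qquad r^2t^{-3}M\les\tilde\nu+\sqrt{d\tilde\nu},\qquad \partial_t\log(M\Pi^+)\le d/2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Here $m=(td,-d,\alpha\eta/p^2)$. Part (a) follows from
\[
|m|\les\sqrt d\max\{1,t\sqrt d\},\qquad M\gtrsim\max\{1,t\sqrt d\}^2(\JB td)^{1/12},\qquad \max\{1,t\sqrt d\}\gtrsim\JB t\sqrt d .
\]
If $M>1$, then $t>d^{-1/2}=(\eta^2+\alpha^2)/|\alpha|$ and $M=t^2d\max\{1,td\}^{1/12}$. This gives the first two claims in (b). For the third, compare $r^2t^{-3}M\le t^{-1}\max\{1,td\}^{1/12}$ with $\tilde\nu\gtrsim t^{-1}(td)^{-1/12}$ when $td\le1$, and with $\sqrt{d\tilde\nu}\gtrsim t^{-1}(td)^{11/24}$ when $td\ge1$. Finally $\partial_t\log M\le3/t$. This is at most $d/2$ if $t\ge24r^4$, and at most $-\partial_t\log\Pi^+$ if $1\le t\le24r^4$.
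\end{proof}

\section{Main propositions and proofs of the theorems}
We state three propositions and deduce the results of the introduction from them. They are proved in Sections \ref{sec:energy}, \ref{sec:zero} and \ref{sec:echo}.

\begin{prop}[Bootstrap]\label{prop:energy}
There is an absolute $\sigma_*\ge22$ such that, for every $\sigma\ge\sigma_*$, the following holds with some $c_\sigma>0$ depending only on $\sigma$.
\begin{enumerate}
\item[(a)] If $\|A^+\wh\theta(t_0)\|_{L^2}\le c_\sigma\kappa$ for some $t_0\ge0$, then $\|A^+\wh\theta(t)\|_{L^2}\le\|A^+\wh\theta(t_0)\|_{L^2}$ for $t\ge t_0$.
\item[(b)] If $\partial_z\theta=0$ and $\|A^-\wh\theta(t_0)\|_{L^2}\le c_\sigma\kappa$, then $\|A^-\wh\theta(t)\|_{L^2}\les\|A^-\wh\theta(t_0)\|_{L^2}$ for $0\le t\le t_0$.
\end{enumerate}
\end{prop}

\begin{prop}[Zero mode]\label{prop:zero}
Let $\sigma=\sigma_*$. If $\sup_{t\ge0}\|A^+\wh\theta\|_{L^2}\le\eps$ and $\eps$ is below an absolute constant, then, with an absolute implicit constant,
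\[
\|\theta_0-\theta_{00}\|_{\G^{\lambda;s}}\les\eps\JB t^{-4}+\eps^2\JB t^{-3}.
\]
\end{prop}

Fix an even function $0\le\varphi\in C_c^\infty(-1,1)$ with integral one, and let $\check\varphi(y)=\int\varphi(\eta)e^{i\eta y}d\eta$. Given $b,\delta>0$ and $K\in3\mathbb N$, set
\begin{gather*}
N=K^3/b,\qquad T=K^2/b,\qquad t_0=\delta T,\qquad t_1=\tfrac32T,\\
g=-\tfrac{4b}\pi\,\check\varphi(y)\sin x,\qquad \psi=2\check\varphi(y)\cos(Kx+Ny).
\end{gather*}

\begin{prop}[Echo chain]\label{prop:echo}
There is an absolute $b_0>0$ such that the following holds for $0<b\le b_0$ and $0<\delta\le\frac12$. For all large $K\in3\mathbb N$ there is $a\in(0,e^{-K/6}]$ such that the solution of \eqref{eq:theta} with $\theta(t_0)=g+a\psi$ satisfies
\[
\|\theta(t_1)\|_{H^2}\ge cK^{5/2},\qquad \|U^{(2)}(t_1)\|_{L^2}\ge cK^{-11/2},
\]
where $c>0$ does not depend on $K$.
\end{prop}

\subsection{Proof of Theorem \ref{thm:stab}}
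Use the weight $A^+$ with radius $\lambda_\infty$ and $\sigma=\sigma_*$. Since $s\ge\frac13$, Lemma \ref{lem:W}(a) gives an absolute $C_1$ such that
\[
A^+(0,\xi)\les r^{\sigma_*+48}e^{\lambda'(1+|\xi|)^s},\qquad \lambda'=(1+\kappa)\lambda_\infty+C_1\kappa^{1/3}.
\]
For the first statement choose $\kappa$ so that $\lambda'<\lambda_{\rm in}$. For the second take $\sigma_0=\sigma_*+48$, and let $\kappa$ be a small absolute multiple of $\lambda^3$, so that $\lambda'\le\lambda$. In both cases, for small $\eps_0$ or $c_0$, Proposition \ref{prop:energy}(a) yields
\[
\|\theta(t)\|_{\G^{\lambda_\infty,\sigma_*;s}}\le\|A^+\wh\theta(t)\|_{L^2}\les\eps\qquad(t\ge0).
\]
The symbols of $U$ and $U^{(2)}$ in the new variables have moduli $(k^2+\alpha^2)^{1/2}p^{-3/2}$ and $d$. For $k\ne0$ these are $O(r^4\JB t^{-3})$ and $O(r^6\JB t^{-4})$, which proves \eqref{dec1}. For $k=0$ they are bounded and vanish at $\alpha=0$, so Proposition \ref{prop:zero} proves \eqref{dec0}. Finally, with $f=\theta_0-\theta_{00}$ and norms in $\G^{\lambda_\infty;s}$, equation \eqref{eq:theta} and Young's inequality give
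\[
\|\partial_t\theta\|\les\|d\theta\|+\eps\|u\|\les\eps\JB t^{-4}+\|f\|+\eps^2\JB t^{-3}+\eps\JB t\|f\| .
\]
Insert \eqref{dec0} and integrate over $[t,\infty)$ to obtain \eqref{scat}. \qed

\subsection{Proof of Theorem \ref{thm:inst}}
We may assume $\sigma\ge\sigma_*$. Take the solutions of Proposition \ref{prop:echo} with $K\to\infty$. Since $t_1=3K^2/(2b)$, they satisfy the two lower bounds. It remains to estimate their values at $t=0$.

Use the weight $A^-$ with radius $2\lambda$. Constants here depend only on $\sigma$ and $\max\{1,\lambda\}$. On the support of $\wh g$ we have $r=1$, so $\|A^-(t_0)\wh g\|_{L^2}\les b$, uniformly in $\kappa$ and $t_0$. Choose $\kappa=C_2b$, with $C_2$ so large that this norm is at most $c_\sigma\kappa/2$. This choice is admissible for small $b$. On the support of $\wh\psi$, Lemma \ref{lem:W}(a) and the identity $\kappa t_0=C_2\delta K^2$ give
\[
A^-(t_0)\les N^{\sigma+1}\exp\big(4\lambda(2N)^s+2C_2b^{2/3}K+C(C_2\delta)^{1/2}K\big).
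\]
For small $\delta$ and $b$, the last two terms in the exponent are at most $K/30$ each. In case (i) the first term is $o(K)$ for any fixed $b$. In case (ii) we take $b=(200\lambda)^3$, which is small if $\lambda_\sigma$ is, and the first term is at most $K/30$. Since $a\le e^{-K/6}$, we get $a\|A^-(t_0)\wh\psi\|_{L^2}\to0$. Proposition \ref{prop:energy}(b) now gives, for large $K$,
\[
\sup_{0\le t\le t_0}\|\theta(t)\|_{\G^{2\lambda,\sigma;s}}\les b .
\]
By Lemma \ref{lem:loc}, $\Theta_{\rm in}=\theta(0)$ has mean zero and $\|\JB Y^4\Theta_{\rm in}\|_{L^2}\les b$. Hence $\int|Y\Theta_{\rm in}|\les b$, and
\[
|\wh\Theta_{\rm in}(0,\eta,0)|^2\le2\int_{|\eta'|\ge|\eta|}|\wh\Theta_{\rm in}\,\partial_\eta\wh\Theta_{\rm in}|(0,\eta',0)\,d\eta'\les b^2e^{-2\lambda|\eta|^s}.
\]
So all the conditions on the data hold once $\eps\ge Cb$. In case (i) we choose $b$ accordingly, and in case (ii) this is the hypothesis. \qed

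\subsection{Proof of Corollary \ref{cor}}
Let $\mathcal O_n\subset\G^{\lambda;s}$ be the set of data for which
\[
\|\theta(t)\|_{H^2}>nt\quad\text{and}\quad\|U^{(2)}(t)\|_{L^2}>nt^{-3}\qquad\text{for some }t\ge n .
\]
It is open by continuous dependence. By Baire's theorem it suffices to show that it is dense. Given $\Theta_{\rm in}$ and $\eps>0$, Theorem \ref{thm:inst} provides $\Theta'\in\mathcal O_n$ of norm less than $\eps$. The data $\Theta_{\rm in}(X,Y+j,Z)+\Theta'$ converge weakly to $\Theta'$ in $H^4$ as $j\to\infty$. On bounded time intervals their solutions are bounded in $C_tH^4\cap C^1_tH^3$. Along subsequences they converge weakly in $H^4$ and strongly in $H^3_{\rm loc}$ at each time, and the velocities converge weakly. Each limit solves \eqref{eq:theta} with datum $\Theta'$, so it is the unique such solution.

By weak lower semicontinuity of norms, these data lie in $\mathcal O_n$ for large $j$. Equation \eqref{eq:theta} is invariant under translations in $y$. Therefore $\Theta_{\rm in}+\Theta'(X,Y-j,Z)\in\mathcal O_n$. \qed

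\section{Main energy estimates}\label{sec:energy}
We prove Proposition \ref{prop:energy}, treating both signs together. Let $\xi=\xi_1+\xi_2$. Subscripts $1,2$ mean evaluation at $\xi_1,\xi_2$, and symbols without a subscript are evaluated at $\xi$. Put $n=\min\{r_1,r_2\}$. We write $f\preceq g$ if $f\les n^Cg$ with an \emph{absolute} exponent $C$. The main step is the pointwise bound
\begin{equation}\label{kernel}
\mathcal Q:=\frac{|A-A_2|\,|m_1\cdot\xi_2|}{A_1A_2}\preceq n^{-\sigma}\mathcal S,\qquad
\mathcal S:=\kappa^{-1}\big(\sqrt{\D\D_1}+\sqrt{\D\D_2}\big).
\end{equation}
We may assume $(k_1,\alpha_1)\ne(0,0)$, since otherwise $m_1=0$.

Let $i\in\{1,2\}$ be an index with $r_i=\max\{r_1,r_2\}$. Then $|r-r_i|\le n$. By Lemma \ref{lem:W}(b) and the definitions,
\[
r\preceq r_i\preceq r,\qquad \nu\preceq\nu_i\preceq\nu,\qquad\text{hence}\qquad
\kappa^{-1}\big(\sqrt{\nu\D}+\sqrt{\nu_i\D_i}\big)\preceq\mathcal S .
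\]
If $k=k_i\ne0$, then $p_i\preceq p$, and so $M\preceq M_i$. If $k=k_i=0$ and $\alpha_i\ne0$, then $d\preceq d_i$, and again $M\preceq M_i$. We also claim that
\begin{equation}\label{E}
E\preceq n^{-\sigma}E_1E_2,\qquad |E-E_i|\preceq n^{-\sigma}E_1E_2\,\frac{\Gamma+r^{1/3}+t\omega}r .
\end{equation}
Indeed, $\Gamma$ and $r^{1/3}$ are subadditive, and $r^\sigma\Pi\les r_i^\sigma\Pi_i$. Since $\Omega$ is concave and nondecreasing,
\[
\Omega(r)-\Omega(r_i)\le\Omega(2n)-\Omega(n)\le\tfrac12\Omega(n).
\]
By Lemma \ref{lem:W}(c), the function $8C_0\Omega+4W$ thus increases by at most $8C_0\Omega(n)+4C_0\log2n$ from $r_i$ to $r$. This proves the first bound. The second follows from the first, from $|E-E_i|\le\max\{E,E_i\}|\log E-\log E_i|$, and from Lemma \ref{lem:W}(b).

\subsection{Transport term}
Suppose $r_1\le r_2$, and write $A-A_2=(E-E_2)M_2+E(M-M_2)$. Lemmas \ref{lem:ne}(a) and \ref{lem:0}(a) give $|m_1|/M_1\preceq\JB t^{-13/12}$. So by \eqref{E} the first summand contributes $\preceq n^{-\sigma}\nu/\kappa$ to $\mathcal Q$. For the second we must show that
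\[
\mathbf T:=\frac{|m_1\cdot\xi_2|}{M_1}\,\frac{|M-M_2|}{M_2}\preceq\mathcal S .
\]
We may assume that $M>1$ or $M_2>1$.

\emph{Case 1: $k_1\ne0$.} By Lemma \ref{lem:ne}(a), and then Lemmas \ref{lem:ne}(b) and \ref{lem:0}(b),
\[
\mathbf T\preceq r\JB t^{-3}(M-1)+r_2\JB t^{-3}(M_2-1)\les\kappa^{-1}\big(\sqrt{\nu\D}+\sqrt{\nu_2\D_2}\big).
\]

\emph{Case 2: $k_1=0$ and $k=k_2\ne0$.} Here $M\preceq M_2$, so Lemma \ref{lem:0}(a) gives $\mathbf T\preceq(|k|t+r)\JB t^{-25/12}$. Lemma \ref{lem:ne}(b), applied at $\xi$ or at $\xi_2$, gives $r\preceq|k|t$ and $|k|\preceq r^{1/3}$. Hence $\mathbf T\preceq\tilde\nu$.

\emph{Case 3: $k=k_1=k_2=0$.} Now $|m_1\cdot\xi_2|/M_1\preceq r\JB t^{-25/12}$, and $r\preceq t$ by Lemma \ref{lem:0}(b). If $\alpha_2\ne0$, then $M\preceq M_2$ and $\mathbf T\preceq\tilde\nu$. If $\alpha_2=0$, then $M_2=1<M\le t^{25/12}d$. Since $d_1\ge\frac14n^{-4}$, we get $\mathbf T\preceq rd\le\sqrt d\preceq\sqrt{dd_1}$.

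\subsection{Reaction term}
Suppose $r_2<r_1$, and use $|A-A_2|\le A+A_2$. We have $E_1\ge n^\sigma$ and $|m_1|/M_1\les\nu_1/\kappa$. With \eqref{E}, this settles the term $A_2$, and also the term $A$ when $M=1$. It remains to show that, when $M>1$,
\[
\mathbf R:=\frac{|m_1\cdot\xi_2|\,M}{M_1M_2}\preceq\mathcal S .
\]
Note that $M>1$ implies $t\approx\JB t$.

\emph{Case 1: $k\ne0$ and $k_2=0$.} Then $M\preceq M_1$, and $m_1^{(1)}$ does not enter $m_1\cdot\xi_2$. So $\mathbf R\preceq\nu_1/\kappa$ by Lemma \ref{lem:ne}(a).

\emph{Case 2: $k\ne0$ and $k_2\ne0$.} We have $t\le|\eta-kt|+|\eta_1-k_1t|+n$. Hence $t\preceq\JB{\eta-kt}$ or $t^2\preceq p_1$. In the first alternative $M\preceq1$ by Lemma \ref{lem:ne}(b), so $\mathbf R\preceq\nu_1/\kappa$. In the second, $|m_1|\preceq1/t$ by \eqref{m}, and $M\les t\omega$. So $\mathbf R\preceq\omega$.

\emph{Case 3: $k=0$ and $k_1\ne0$.} Since $t\ge2|\eta|$, we have $|\eta_1-k_1t|\ge t/2-n$, and so $t^2\preceq p_1$. By \eqref{m} and Lemma \ref{lem:0}(b), $\mathbf R\preceq r^2t^{-3}M\les\kappa^{-1}\sqrt{\nu\D}$.

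\emph{Case 4: $k=k_1=k_2=0$.} Here $M\preceq M_1$. If $\alpha_2\ne0$, then $\mathbf R\preceq1/M_2\preceq\tilde\nu$ by Lemma \ref{lem:0}(a). If $\alpha_2=0$, then $\alpha=\alpha_1$ and $|m_1\cdot\xi_2|\le nd_1$. So $\mathbf R\preceq d_1\preceq\sqrt{dd_1}$.

This proves \eqref{kernel}.

\subsection{Proof of Proposition \ref{prop:energy}}
We compute on the Friedrichs approximations of Appendix \ref{app:wp}, and pass to the limit by Fatou's lemma. Choose $\sigma_*$ so that \eqref{kernel} gives $\mathcal Q\les(r_1^{-2}+r_2^{-2})\mathcal S$ for $\sigma\ge\sigma_*$. Since $\nabla\cdot u=0$, we have $\langle u\cdot\nabla A\theta,A\theta\rangle=0$. Since $r^{-2}\in L^2_\xi$, Young's inequality yields
\begin{equation}\label{tri}
|\langle A(u\cdot\nabla\theta),A\theta\rangle|
\les\iint\mathcal Q\,|A\wh\theta|(\xi)\,|A\wh\theta|(\xi_1)\,|A\wh\theta|(\xi_2)\,d\xi_1d\xi_2
\les\frac{\|A\wh\theta\|_{L^2}}\kappa\,\|\sqrt\D A\wh\theta\|_{L^2}^2 .
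\end{equation}
Lemmas \ref{lem:ne}(b) and \ref{lem:0}(b) give $\partial_t\log A^+-d\le-c\D$. Hence
\[
\frac12\frac d{dt}\|A^+\wh\theta\|_{L^2}^2\le-\big(c-C\kappa^{-1}\|A^+\wh\theta\|_{L^2}\big)\|\sqrt\D A^+\wh\theta\|_{L^2}^2,
\]
and (a) follows by continuity.

In (b) only $\alpha=0$ occurs. For $k=0$ we then have $d=0$ and $M=1$. For $k\ne0$ we have $d=k^{-2}\JB{t-\eta/k}^{-4}$. This is at most $\omega$ if $\eta/k\ge1$, and is $O(\JB t^{-4})$ otherwise. Thus $\partial_t\log A^--d\ge c\D-C\JB t^{-4}$. By \eqref{tri}, as long as $\|A^-\wh\theta\|_{L^2}/\kappa$ is small,
\[
\frac d{dt}\|A^-\wh\theta\|_{L^2}^2\ge-C\JB t^{-4}\|A^-\wh\theta\|_{L^2}^2 .
\]
Integration backward from $t_0$ and continuity prove (b). \qed

\section{Decay of the zero mode}\label{sec:zero}
We prove Proposition \ref{prop:zero} by energy estimates and interpolation, as is customary for stratified fluids at rest (compare \cite{DGL,E}). Write $\|\cdot\|_n=\|\cdot\|_{\G^{\lambda,n;s}}$ and $f=\theta_0-\theta_{00}$. The hypothesis and Lemma \ref{lem:0}(a) give $\|\theta\|_{22}\le\eps$ and $\|f\|_{17}\les\eps\JB t^{-2}$. Since $u_0^{(2)}=-df$,
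\begin{equation}\label{eq:f}
\partial_tf+(1-\partial_y\theta_{00})\,df=S,
\end{equation}
where $S$ is $-(u_{\ne}\cdot\nabla\theta_{\ne})_0-u_0^{(2)}\partial_yf-u_0^{(3)}\partial_zf$ with its $z$-average removed. The space $\G^{\lambda,16;s}$ is an algebra, uniformly in $\lambda$. So Lemma \ref{lem:ne}(a) gives $\|S\|_{16}\les\eps^2\JB t^{-3}$.

Let $h(t,y,z)$ have zero $z$-average and solve \eqref{eq:f} with $S=0$ for $t\ge t'$. Multiplication by $\partial_y\theta_{00}$ preserves $\alpha$. A shift of $\eta$ by $\zeta$ changes $r^ne^{\lambda|\xi|^s}d^{-1/2}$ by a factor at most $C\JB\zeta^{n+2}e^{\lambda|\zeta|^s}$. For $n\in\{0,16\}$ it follows that $\|d^{-1/2}(\partial_y\theta_{00}\,dh)\|_n\les\eps\|\sqrt d\,h\|_n$. For small $\eps$ we obtain
\[
\frac d{dt}\|h\|_n^2\le-\|\sqrt d\,h\|_n^2\le-\tfrac14\|h\|_{n-2}^2 .
\]
Thus $\|h\|_{16}$ does not increase. The interpolation $\|h\|_0\le\|h\|_{-2}^{8/9}\|h\|_{16}^{1/9}$ then gives
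\[
\frac d{dt}\|h\|_0^2\le-\tfrac14\|h\|_0^{9/4}\|h(t')\|_{16}^{-1/4},\qquad\text{so}\qquad
\|h(t)\|_0\les\JB{t-t'}^{-4}\|h(t')\|_{16}.
\]
By Duhamel's formula,
\[
\|f(t)\|_0\les\eps\JB t^{-4}+\eps^2\int_0^t\JB{t-t'}^{-4}\JB{t'}^{-3}dt'\les\eps\JB t^{-4}+\eps^2\JB t^{-3},
\]
which is the claim. \qed

\section{Estimates of the echo chain}\label{sec:echo}
We prove Proposition \ref{prop:echo}. In this section functions do not depend on $z$, we write $\xi=(k,\eta)$, and $\|\cdot\|$ is the norm of $L^1_\xi$. We take $t\in[t_0,t_1]$ and $K$ large. Constants may depend on $b$ and $\delta$ but not on $K$, so that $t\approx T\approx K^2$.

\subsection{The perturbation equation}
For $k\ne0$ put $\tau=\eta/k$. Then $m=(\tau,-1)\,k^{-2}\JB{t-\tau}^{-4}$. Define
\[
\mm=\frac{T+|\tau|}{k^2\JB{t-\tau}^4}\,\one_{k\ne0},\qquad
\R=\{k\ne0,\ t_0/2\le\tau\le2T\},\qquad q(t)=\frac2{\pi\JB t^4}.
\]
Note that $\int q=1$. Outside $\R$ we have $\mm\les T^{-3}$. On $\R$ we have $\mm\approx\mu\,q(t-\tau)$, where
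\begin{equation}\label{mu}
\mu=\frac{b\tau}{k^2}=\Big(\frac\tau T\Big)^3\Big(\frac N\eta\Big)^2\le\frac{2K^2}{k^2}.
\end{equation}
Equation \eqref{eq:theta} reads $\partial_t\wh\theta=-d\wh\theta+\B(\wh\theta,\wh\theta)$, with
\[
\B(F,F')(\xi)=-i\int m(\xi_1)\cdot(\xi-\xi_1)\,F(\xi_1)F'(\xi-\xi_1)\,d\xi_1 .
\]
Let $F^{\rm b}$ be its solution with $F^{\rm b}(t_0)=\wh g$. For small $b_0$, Proposition \ref{prop:energy}(a) with $\lambda=s=1$ and $\kappa=\frac14$ bounds $e^{|\xi|}F^{\rm b}$ in $L^2$. Since $d\le|m|\les r^6t^{-3}$ and $\mm\les r^5T^{-3}$, it follows that
\begin{equation}\label{bg}
\|e^{|\xi|/2}(F^{\rm b}-\wh g)\|\les T^{-2},\qquad \|e^{|\xi|/2}\mm F^{\rm b}\|\les T^{-3}.
\end{equation}
The difference $F=\wh\theta-F^{\rm b}$ satisfies $F(t_0)=a\wh\psi\ge0$ and
\begin{gather}
\partial_tF=-dF+\mathcal KF+\mathcal E,\qquad \mathcal KF=\B(\one_\R F,\wh g),\label{eq:F}\\
\mathcal E=\B(F^{\rm b}+F,F)+\B(\one_\R F,F^{\rm b}-\wh g)+\B(\one_{\R^c}F,F^{\rm b}).\notag
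\end{gather}
We have $\wh g(\pm1,\cdot)=\pm\frac{2ib}\pi\varphi$. So the kernel of $\mathcal K$ from $(k,\eta)\in\R$ to $(k\pm1,\eta+\zeta)$ is
\begin{equation}\label{K}
b\,k^{-2}(\tau\mp\zeta)\,q(t-\tau)\,\varphi(\zeta)\ \ge0 .
\end{equation}

\subsection{Lower bound for the leading part}
Let $F^0$ solve \eqref{eq:F} with $\mathcal E=0$ and $F^0(t_0)=a\wh\psi$. By \eqref{K}, $F^0\ge0$. Put $K'=2K/3$ and
\[
G(t)=\int_0^t3\log_+\Big(\frac{t'}T\Big)\frac{N\,dt'}{t'^2},\qquad\text{so that}\qquad
G(t_1)=\int_{K'}^K3\log\frac Kk\,dk=\big(1-2\log\tfrac32\big)K>\frac K6 .
\]
For $K'\le k\le K$ let $S_k=\{(k,\eta):|\eta-N|\le K-k+1\}\subset\R$ and $T_k=N/(k+\frac12)\in[t_0,t_1]$. On $S_k$ we have $|\tau-N/k|\le1$, $\partial_tF^0\ge-dF^0$ and $\int d\,dt\les K^{-2}$. Moreover $\int_{T_k}^{T_{k-1}}q(t-\tau)dt\ge1-CK^{-3}$. In Duhamel's formula, keep only the transfer from $S_k$ to $S_{k-1}$. Since $bN=K^3$, this gives
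\[
\int_{S_{k-1}}F^0(T_{k-1})\ge\Big(1-\frac C{K^2}\Big)\frac{K^3}{k^3}\int_{S_k}F^0(T_k)\qquad(K'<k\le K).
\]
Multiplying these inequalities, we conclude that
\begin{equation}\label{lower}
\int_{S_{K'}}F^0(t_1)\gtrsim a\prod_{K'<k\le K}\frac{K^3}{k^3}\gtrsim a\,e^{G(t_1)} .
\end{equation}

\subsection{A weight with the same growth rate}
Let $\Lambda$ be a large constant, let $L=6\log K$, and let $\rho(t)\in[0,1/K]$ be nonincreasing and Lipschitz. Define
\begin{gather*}
\Psi(t,\eta)=-G(t)+\frac{\Lambda T+L\operatorname{dist}(\eta,N\mathbb Z)}t,\qquad
[\xi]=K+|k|+\frac{|\eta|}T,\qquad w=e^{\Psi+\rho[\xi]},\\
h(t)=q(t)\Big(1+\frac{\JB t^2}K\Big),\qquad
I(t,\xi)=\one_\R\int_t^\infty e^{\Psi(t',\eta)-\Psi(t,\eta)}h(t'-\tau)\,dt',\\
B_k=1+\frac K{k^2},\qquad \A=w\Big(\frac1{20K}+B_kI\Big),
\end{gather*}
where $B_kI=0$ outside $\R$. Since $\Psi$ decreases in time, $I\le\int h=1+2/K\le2$. The distance term is there to control the frequencies $|\eta|<N$, whose echoes are stronger than those of the packet.

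\begin{lemma}\label{lem:lyap}
If $\Lambda$ and then $K$ are large enough, every solution of $\partial_tF=-dF+\mathcal KF+S$ satisfies
\[
\frac d{dt}\|\A F\|+\frac cK\|\one_\R w\mm F\|+|\dot\rho|\,\|\A[\xi]F\|\le\|\A S\| .
\]
\end{lemma}

\begin{proof}
Constants in this proof do not depend on $\Lambda$. We have
\[
\partial_t\A\le\dot\rho[\xi]\A-\one_\R wB_kh(t-\tau).
\]
We show that the last term absorbs $\mathcal K$, with $\frac1{20K}w\mu q(t-\tau)$ to spare. By symmetry, take $\xi\in\R$ with $k\ge1$. Let $|\zeta|\le1$, mark values at $(k\pm1,\eta+\zeta)$ by a subscript $\pm$, and put $\beta=\JB{t-\tau}$. Then $(\tau+1)w_\pm\le(1+4/K)\tau w$. By \eqref{K}, it suffices to show that
\[
\Big(1+\frac4K\Big)\mu\Big(\frac1{10K}+B_{k+1}I_++B_{k-1}I_-\Big)+\frac\mu{20K}\le B_k\Big(1+\frac{\beta^2}K\Big).
\]
By \eqref{mu}, the terms on the left without $I_\pm$ sum to at most $\mu/(4K)\le(B_k-1)/2$. So it is enough to prove
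\begin{equation}\label{goal}
\Big(1+\frac4K\Big)\mu\,(B_{k+1}I_++B_{k-1}I_-)\le\frac{1+B_k}2\Big(1+\frac{\beta^2}K\Big).
\end{equation}
Since $B_{k\pm1}I_\pm\le4B_kI_\pm$, this holds whenever
\begin{equation}\label{easy}
16\mu(I_++I_-)\le1+\beta^2/K .
\end{equation}
In particular we may assume $1+\beta^2/K<64\mu$. By \eqref{mu}, this gives $k\les K$ and $k\beta\les K^{3/2}=o(T)$.

For any fixed $c>0$, the integral of $h$ over $\{|t'|\ge cT/k\}$ is $O(k/(KT))$, and $\mu k/(KT)\les1/K$. Now $(k+1)(t-\tau_+)=k(t-\tau)+t-\zeta\ge t/2$. Therefore
\begin{equation}\label{I+}
\mu I_+\les1/K .
\end{equation}
If $I_-=0$, then \eqref{easy} follows. Otherwise $k\ge2$, and for $t'\ge t$ we put $\phi=\eta_-(1/t-1/t')\ge0$. Then
\begin{equation}\label{phi}
|\phi-1|=\Big|\frac{k(\tau-t)+\zeta}t-\frac{(k-1)(\tau_--t')}{t'}\Big|\les\frac kT\big(\beta+|t'-\tau_-|\big).
\end{equation}

\emph{Case 1: $\eta_-\le N/2$.} The exponent in $I_-$ is at most $-L\phi$. By \eqref{phi}, $\phi\ge\frac12$ unless $|t'-\tau_-|\gtrsim T/k$. Hence $\mu I_-\les K^2e^{-L/2}+1/K\les1/K$, and \eqref{easy} holds.

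\emph{Case 2: $\eta_->N/2$.} Now $k\approx K$, $\mu\approx1$ and $B_{k\pm1}=1+O(1/K)$. Put $\chi=N/\eta_-\in[c,2]$ and $l=3\log_+(t/T)\in[0,2]$. We have $G(t')-G(t)\ge\chi l\phi$ and $\operatorname{dist}(\eta_-,N\mathbb Z)\ge(N-\eta_-)_+$. So the exponent in $I_-$ is at most $-\gamma\phi$, where
\[
\gamma=\chi l+2(\chi-1)_++\Lambda\chi/K\in[0,7].
\]
Since $0\le l\le2$ and $\log\chi\le\chi-1$, we have $\chi l+2(\chi-1)_+\ge l+2\log\chi$. By \eqref{mu} and $\beta\les K^{1/2}$, we have $l+2\log\chi\ge\log\mu-C/K$. Thus $\mu e^{-\gamma}\le e^{(C-c\Lambda)/K}$.

Next, $e^{-\gamma\phi}\le\min\{1,\,e^{-\gamma}+7|\phi-1|\}$. The function $q$ has a finite first moment, and $\int(h-q)=2/K$. So \eqref{phi} gives $I_-\le e^{-\gamma}+C\beta/K$. With \eqref{I+}, the left side of \eqref{goal} is at most $1+(C\beta-c\Lambda)/K$. This is at most $1+\beta^2/K$ once $c\Lambda\ge C^2$.
\end{proof}

\subsection{Nonlinear terms and proof of Proposition \ref{prop:echo}}
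Fix $\Lambda$ as in Lemma \ref{lem:lyap}. The function $e^Gw$ is submultiplicative in $\xi$, and $e^Gw\les e^{|\xi|/4}$. For $\xi=\xi_1+\xi_2$, the identity $m_1\cdot\xi_1=0$ gives
\[
|m_1\cdot\xi_2|\le\mm_1\min\{|k_2|+|\eta_2|/T,\ |k|+|\eta|/T\}.
\]
Also $\A\les w(1+\one_\R K/k^2)$, and $|k|+|\eta|/T\le3|k|$ on $\R$. Hence $\A(\xi)|m_1\cdot\xi_2|\les w(\xi)\,\mm_1[\xi_2]$, and
\begin{equation}\label{bil}
\|\A\B(F,F')\|\les e^G\|w\mm F\|\,\|w[\xi]F'\| .
\end{equation}
Put $\mathcal N=\|\A F\|$, $\mathcal Y=\|\one_\R w\mm F\|$ and $\mathcal Z=\|\A[\xi]F\|$. Since $w\le20K\A$,
\[
K\|wF\|\le\|w[\xi]F\|\les K\mathcal Z,\qquad \|\one_{\R^c}w\mm F\|\les T^{-3}\|wF\|\les T^{-3}K\mathcal N .
\]
Apply \eqref{bil} and \eqref{bg} to the three terms of $\mathcal E$. As long as $Ke^G\mathcal N\le1$, we get
\begin{equation}\label{err}
\|\A\mathcal E\|\le C_3K(T^{-3}+e^G\mathcal Y)\mathcal Z+C_3K^{-3}\mathcal Y .
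\end{equation}

We let the solution determine the loss of analyticity, a device due to Chemin \cite{C}. For a small constant $\varsigma\le\frac12$, set
\[
a=\varsigma^2K^{-3}e^{-G(t_1)},\qquad \rho(t_0)=\frac1K,\qquad \dot\rho=-\frac{C_3K}\varsigma\,(T^{-3}+e^G\mathcal Y).
\]
To make all these norms finite, we work with the Friedrichs approximation of \eqref{eq:F}, in which the right side is multiplied by $\one_{r\le R}$ with $R\ge2N$. This affects neither \eqref{lower}, Lemma \ref{lem:lyap} nor \eqref{err}, and $\rho$ then solves an ordinary differential equation. The implicit constants in the next three displays do not depend on $R$ or $\varsigma$.

On the support of $\wh\psi$ we have $\A(t_0)\les1$, so $\mathcal N(t_0)\les a$. As long as $\rho\ge0$ and $Ke^G\mathcal N\le1$, Lemma \ref{lem:lyap} and \eqref{err} give
\[
\mathcal N(t)+\frac12\int_{t_0}^t\Big(\frac cK\mathcal Y+|\dot\rho|\mathcal Z\Big)dt'\le\mathcal N(t_0)\les a .
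\]
Consequently
\[
Ke^G\mathcal N\les K^{-2},\qquad \int_{t_0}^t|\dot\rho|\les\frac1{\varsigma K^3}+\frac\varsigma K,\qquad
\int_{t_0}^t\|\A\mathcal E\|\les(\varsigma+K^{-2})\,a .
\]
For small $\varsigma$ and then large $K$, the two conditions therefore persist up to $t_1$.

Now apply Lemma \ref{lem:lyap} to $F-F^0$, which vanishes at $t_0$ and has source $\mathcal E$. On $S_{K'}$ we have $|t_1-\tau|\le1$, and $\Psi$ varies by $O(1)$ on $[t_1,t_1+1]$. So $\A(t_1)\gtrsim e^{-G(t_1)}$ there, and
\[
\int_{S_{K'}}|F-F^0|(t_1)\les(\varsigma+K^{-2})\,a\,e^{G(t_1)} .
\]
Fix $\varsigma$ so small that \eqref{lower} dominates this error. Then $\int_{S_{K'}}|F(t_1)|\gtrsim K^{-3}$, and this bound passes to the limit $R\to\infty$.

By \eqref{bg}, $F^{\rm b}$ is exponentially small on $S_{K'}$. This set has length at most $K$, so the Cauchy--Schwarz inequality gives $\|\wh\theta(t_1)\|_{L^2(S_{K'})}\gtrsim K^{-7/2}$. On $S_{K'}$ we have $\eta\approx K^3$ and $|m^{(2)}(t_1)|\approx K^{-2}$. The two lower bounds follow. \qed

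\appendix
\section{Estimates of the echo weight}\label{app:W}

\begin{proof}[Proof of Lemma \ref{lem:W}]
The terms $j^{-2}\beta_j^{-2}$ contribute $O(1)$ to $W^\pm$, so they can be ignored in (a) and (c).

(a) For $0<\gamma\le1$ we have $\omega_j\le\mu_j^\gamma\beta_j^{-1-\gamma}$, and so $\int_{\mathbb R}\omega_jdt\le C_\gamma\mu_j^\gamma$. The first bound follows from
\begin{equation}\label{sum}
\sum_j\min\{1,\mu_j\}\le\sum_j\min\{\mu_j^{1/4},\mu_j\}\les(\kappa r)^{1/3}.
\end{equation}
For the second take $\gamma=\frac12$. The indices $j\ge r/(2t)$ contribute $\les\sum_{j\ge r/(2t)}\mu_j^{1/2}\les(\kappa t)^{1/2}$. For $j<r/(2t)$ we have $\beta_j\ge r/(2j)$ on $[0,t]$, hence $\omega_j\les1/r$. These indices contribute $O(1)$ in total.

(b) From $r$ to $r'$, each of $\mu_j$ and $\beta_j$ changes by a factor at most $2n$. This gives the first bound. For $W_j=\int_t^\infty\omega_jdt'=\int_{t-r/j}^\infty\frac{\mu_j\,dv}{\JB v(\JB v+\mu_j)}$, differentiation gives
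\begin{equation}\label{dW}
0\le\partial_rW_j\le W_j/r+\omega_j/j .
\end{equation}
Now use $r/j\le t+\beta_j$, $\beta_j\omega_j\le\min\{1,\mu_j\}$ and \eqref{sum}. The other terms of $W^+$ contribute $\sum_jrj^{-3}\beta_j^{-2}\le t\omega+C$ to $r\partial_rW^+$. For $W^-$ use $W^-(t,r)=W^+(0,r)-W^+(t,r)$.

(c) By the last identity and the second bound in (a), it suffices to treat $W^+$. Let $r'<r$. If $r\le2n$, use (a). Otherwise $r'\ge r/2$, and we integrate \eqref{dW} over $\varkappa\in[r',r]$. The terms $W_j/\varkappa$ contribute $\les n(\kappa r)^{1/3}/r\le(\kappa n)^{1/3}$. So do the terms $\omega_j/j$ with $jt\notin[r/4,2r]$, because for them $j\beta_j\ge r/4$ and $\omega_j/j\le4\min\{1,\mu_j\}/r$.

If other indices exist, they satisfy $j\approx J:=r/t\ge\frac12$ and $\mu_j\approx\mu:=\kappa t^3/r^2$. For them
\[
\frac{\omega_j(t,\varkappa)}j\les\chi(\varkappa-jt),\qquad \chi(v):=\frac{\mu}{J\JB{v/J}(\JB{v/J}+\mu)}\le\frac2{\JB v},\qquad \int_{\mathbb R}\chi\les\mu^{1/3}.
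\]
The function $\Xi(v)=\int_{r'}^r\chi(\varkappa-v)d\varkappa$ increases up to $v=(r+r')/2$ and decreases afterwards. Therefore
\[
\sum_j\Xi(jt)\le2\sup\Xi+\frac1t\int_{\mathbb R}\Xi\les\log2n+\frac{n\mu^{1/3}}t\le\log2n+(\kappa n)^{1/3}.\qedhere
\]
\end{proof}

\section{Well-posedness and localization}\label{app:wp}
We use the standard $H^n$ theory, $n\ge3$, for \eqref{eq}. The velocity has no modes with $k=\alpha=0$, so $\|U\|_{H^{n+2}}\les\|\Theta\|_{H^n}$ and $\|U\|_{L^2\cap L^\infty}\les\|\Theta\|_{L^2}$. The transport equation then bounds $\Theta$ in $L^2\cap L^\infty$ on bounded time intervals. Interior $W^{2,4}$ estimates for the Stokes system bound $\|\nabla U\|_{L^\infty}$ by this norm. The usual energy method therefore gives a unique solution, global in both time directions and continuous in the data, with bounds depending only on the time interval and the $H^n$ norm of the data.

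The Friedrichs approximations of \eqref{eq:theta} and \eqref{eq:F} are obtained by truncating the data and the equation to $\{r\le R\}$. They converge to the solution in $L^2$, uniformly on bounded time intervals. This follows from the $L^2$ estimate for the difference, since $m$ is bounded on such intervals and $\nabla\cdot u=0$.

\begin{lemma}\label{lem:loc}
Let $\theta$ be a $z$-independent solution with $\sup_{[0,t_0]}\|\theta\|_{H^{10}}\le1$ and $\JB y^4\theta(t_0)\in L^2$. Then $\int\theta(0)=\int\theta(t_0)$, and $\|\JB y^4\theta(0)\|_{L^2}\les\|\JB y^4\theta(t_0)\|_{L^2}$ with an absolute constant.
\end{lemma}

\begin{proof}
The operator $f\mapsto df+(mf)\cdot\nabla\theta$ is bounded on $L^2(\JB y^8)$ for $t\in[0,t_0]$, so the weighted norm stays finite. Conservation of the mean follows by integrating \eqref{eq:theta}.

Let $\mathcal J=\exp\int_0^td\,dt'$. The symbols $\mathcal J^{\pm1}$ and their $\eta$-derivatives are bounded uniformly in $t$. So $\mathcal J^{\pm1}$ are uniformly bounded on $L^2(\JB y^8)$, and $\partial_t(\mathcal J\theta)=-\mathcal J(u\cdot\nabla\theta)$. Since $|\partial_\eta^jm|\les r^5\JB t^{-4}$ for $j\le2$,
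\[
\|\JB y^4u\cdot\nabla\theta\|_{L^2}\le\|\JB y^2u\|_{L^2}\|\JB y^2\nabla\theta\|_{L^\infty}
\les\frac{\|\JB y^2\theta\|_{H^5}^2}{\JB t^4}\les\frac{\|\JB y^4\theta\|_{L^2}\|\theta\|_{H^{10}}}{\JB t^4}.
\]
The last step is an integration by parts. Gronwall's inequality finishes the proof.
\end{proof}

\begin{thebibliography}{99}
\bibitem{B} J. Bedrossian, Nonlinear echoes and Landau damping with insufficient regularity, \emph{Tunis. J. Math.} 3 (2021), 121--205.
\bibitem{BM} J. Bedrossian and N. Masmoudi, Inviscid damping and the asymptotic stability of planar shear flows in the 2D Euler equations, \emph{Publ. Math. IH\'ES} 122 (2015), 195--300.
\bibitem{C} J.-Y. Chemin, Le syst\`eme de Navier--Stokes incompressible soixante dix ans apr\`es Jean Leray, \emph{S\'emin. Congr.} 9 (2004), 99--123.
\bibitem{DGL} A.-L. Dalibard, J. Guillod and A. Leblond, Long-time behavior of the Stokes-transport system in a channel, arXiv preprint, 2023.
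\bibitem{DM} Y. Deng and N. Masmoudi, Long-time instability of the Couette flow in low Gevrey spaces, \emph{Comm. Pure Appl. Math.} 76 (2023), 2804--2887.
\bibitem{E} T. M. Elgindi, On the asymptotic stability of stationary solutions of the inviscid incompressible porous medium equation, \emph{Arch. Ration. Mech. Anal.} 225 (2017), 573--599.
\bibitem{IJ} A. D. Ionescu and H. Jia, Inviscid damping near the Couette flow in a channel, arXiv:1808.04026.
\bibitem{IPWW} A. D. Ionescu, B. Pausader, X. Wang and K. Widmayer, Nonlinear Landau damping and wave operators in sharp Gevrey spaces, arXiv:2405.04473.
\bibitem{LMZ} H. Li, N. Masmoudi and W. Zhao, Asymptotic stability of two-dimensional Couette flow in a viscous fluid, arXiv:2208.14898.
\bibitem{L} Y. Luo, Infinitely many plasma echo cascades and Sobolev norm divergence at the Gevrey-3 threshold, arXiv:2611.25540.
\bibitem{MSZ} N. Masmoudi, B. Said-Houari and W. Zhao, Stability of Couette flow for 2D Boussinesq system without thermal diffusivity, arXiv:2010.01612.
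\bibitem{SZZ2} D. Sinambela, W. Zhao and R. Zi, Asymptotic stability of the two-dimensional Couette flow for the Stokes-transport equation in a finite channel, arXiv:2405.12166.
\bibitem{SZZ3} D. Sinambela, W. Zhao and R. Zi, Asymptotic stability of the three-dimensional Couette flow for the Stokes-transport equation, arXiv:2405.12173.
\bibitem{ZZ} W. Zhao and R. Zi, Stability of plasma echo growth and the sharp Sobolev stability threshold for the Vlasov--Poisson--Landau equation, arXiv:2611.20080.
\bibitem{Z} C. Zillinger, On echo chains in the linearized Boussinesq equations around traveling waves, arXiv:2103.15441.
\end{thebibliography}

\end{document}
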